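\documentclass[a4paper,10pt,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rque}[thm]{Remark}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\G}{\mathbf{G}}\newcommand{\Hb}{\mathbf{H}}\newcommand{\T}{\mathbf{T}}
\newcommand{\B}{\mathbf{B}}\newcommand{\U}{\mathbf{U}}\newcommand{\W}{\mathbf{W}}
\newcommand{\Lb}{\mathbf{L}}\newcommand{\Pb}{\mathbf{P}}\newcommand{\F}{\mathrm{F}}
\newcommand{\R}{\mathrm{R}}\newcommand{\DD}{\mathrm{D}}\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\HH}{\mathbb{H}}\newcommand{\V}{\mathbb{V}}\newcommand{\EE}{\mathbb{E}}
\newcommand{\II}{\mathbb{I}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}
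\newcommand{\cP}{\mathcal{P}}\newcommand{\cX}{\mathcal{X}}\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cT}{\mathcal{T}}\newcommand{\cD}{\mathcal{D}}\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\tr}{tr}

\title{Splendid Jordan decomposition at all non-defining primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\textbf{Abstract.} Eteve constructed a Jordan decomposition for the $\ell$-adic representations of a finite reductive group when $\ell$ is not a torsion prime of the dual group. He conjectured that this restriction is unnecessary and that the equivalence is splendid. We construct the equivalence for every $\ell\neq p$. We prove that it is a Morita equivalence with an explicit endopermutation source, and that it is induced by a splendid Rickard complex.

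\tableofcontents

\section{Introduction}

\subsection{Overview}

Let $\G$ be a connected reductive group over $\overline{\mathbb F}_q$, with the Frobenius endomorphism $\F$ of an $\mathbb F_q$-structure. Let $\ell$ be a prime other than the characteristic $p$, and put $\Lambda=\overline{\Z}_\ell$. By Brou\'e and Michel \cite{BM}, $\Lambda\G^\F$ is a product of algebras $\Lambda\G^\F e_s$ indexed by the rational classes of semisimple $\ell'$-elements $s$ of the dual group $\G^*$. To $s$ is attached a possibly disconnected endoscopic group $\Hb_s$ \cite{LY}. Its identity component $\Hb$ is dual to the connected centralizer of $s$, and it shares a maximal torus $\T$ with $\G$. Let $e_1$ be the sum of the unipotent block idempotents of $\Hb^\F$.

\begin{thm}[{Eteve \cite[Theorem 1.3.7]{E}}]
If $\ell$ is not a torsion prime for $\G^*$, there is a $t$-exact equivalence $\DD(\Lambda\Hb_s^\F e_1)\cong\DD(\Lambda\G^\F e_s)$ which preserves Deligne--Lusztig complexes.
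\end{thm}

Two conjectures close Section 5 of that paper. Conjecture 5.15.1 asks for such an equivalence for all $\ell\ne p$. Conjecture 5.15.2 asks that it be splendid. We address both. Besides the preliminaries, the paper has three sections.
\begin{enumerate}
\item Section \ref{sec:hecke} proves endoscopy for integral Hecke categories at every $\ell$.
\item Section \ref{sec:pcs} constructs parabolic character sheaves whose global sections are $\ell$-permutation modules.
\item Section \ref{sec:jordan} transports these sheaves from $\Hb$ to $\G$ and proves the main theorem.
\end{enumerate}

\subsection{Jordan decomposition}

We say that $g\in\G$ and $h\in\Hb$ \emph{match} if some element of $\T$ is $\G$-conjugate to $g$ and $\Hb$-conjugate to $h$. A \emph{matching subgroup} of $\G^\F\times\Hb^\F$ is an $\ell$-subgroup consisting of matching pairs. It projects injectively to both factors.

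\begin{thm}[Splendid Jordan decomposition]\label{main}
For every prime $\ell\neq p$ and every $s$, there is a $(\Lambda\G^\F e_s,\Lambda\Hb_s^\F e_1)$-bimodule $M$ with the following properties.
\begin{enumerate}
\item $M$ induces a Morita equivalence which preserves Deligne--Lusztig complexes.
\item Each indecomposable summand of $M$ has a matching subgroup as a vertex and has an endopermutation source. The source is a summand of the lattice $\mu(\sigma_\G)$ of Sections \ref{sec:lattices} and \ref{sec:sigma}.
\item $M$ is quasi-isomorphic to a splendid Rickard complex.
\end{enumerate}
When $\ell$ is not a torsion prime for $\G^*$, points (ii) and (iii) hold for the equivalence constructed in \cite{E}.
\end{thm}

In (iii) we mean a bounded complex $C$ of $\ell$-permutation bimodules with matching vertices, such that the tensor products of $C$ and $C^*$, in either order, are homotopy equivalent to the regular bimodules. On each block, all the vertices lie up to conjugacy in a single matching subgroup, so $C$ is splendid in the sense of \cite{Ric}.

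A Morita equivalence with endopermutation source preserves defect groups and fusion systems \cite[\S7]{Puig}. We obtain the following.

\begin{corol}
Every $\ell$-block of $\G^\F$ is Morita equivalent and splendidly Rickard equivalent, over $\overline\Z_\ell$ and over $\overline{\mathbb F}_\ell$, to a unipotent block of some $\Hb_s^\F$. The two blocks have isomorphic defect groups and equivalent fusion systems.
\end{corol}

Here is how these statements relate to earlier work.
\begin{enumerate}
\item When the centralizer of $s$ is a Levi subgroup, the Morita equivalence is due to Brou\'e \cite{Bro} for tori and to Bonnaf\'e--Rouquier \cite{BR} in general. Splendidness, and the extension to centralizers whose identity component is a Levi subgroup, are the subject of \cite{BDR,Ruh}. These methods do not apply to isolated elements.
\item For $\overline\Q_\ell$-coefficients the equivalence is due to Lusztig--Yun \cite{LY}. For integral coefficients and isolated non-central $s$, point (i) is new at the torsion primes. To our knowledge, points (ii) and (iii) are new for such $s$ without any condition on $\ell$ being needed for their novelty: they were open in general at non-torsion primes as well.
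\item Section \ref{sec:hecke} follows the Soergel theory of \cite{BY,BezR,Gou,E}. Related integral arguments appear in \cite{Tay,EE}, and other modular forms of endoscopy in \cite{San,DLYZ}.
\item For a Borel subgroup and projective stalks, the sheaves of Section \ref{sec:pcs} are the tilting sheaves of \cite{E2}. The passage from (ii) to (iii) is Rickard's method of endosplit resolutions \cite[\S7]{Ric}; see also \cite{Hua}.
\end{enumerate}

\begin{rque}
The equivalence of \cite{E} is shown there to depend only on a pinning, and to be compatible with isogenies and automorphisms. Our construction involves auxiliary choices, and we do not prove these refinements at torsion primes. We do not treat the Suzuki and Ree groups.
\end{rque}

The difficulty in (ii) is that the trace formalism produces isomorphisms only in derived categories, where vertices cannot be seen. We get around it by writing each block of $\Hb^\F$ in terms of a perverse sheaf which is filtered both by standard and by costandard objects, with coefficients twisted permutation lattices for proper Levi subgroups. By induction, endoscopy preserves this property. Theorem \ref{thm:sections} shows that the property forces the global sections to be an $\ell$-permutation module.

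\subsection{Notations}

We follow \cite{E}. Fix an $\F$-stable pinning of $\G$, with Borel subgroup $\B=\T\U$, root system $\Phi$ and Weyl group $\W$. We view $s$ as a point of the dual torus, of order prime to $p\ell$, and put
$$\zeta(\alpha)=\alpha^\vee(s),\qquad \Phi_s=\{\alpha\in\Phi:\zeta(\alpha)=1\}.$$
Let $\W_s$ be the stabilizer of $s$, let $\W_s^\circ$ be the Weyl group of $\Phi_s$, and put $\Gamma_s=\W_s/\W_s^\circ$. A rational class is given by a coset $\beta=\W_s^\circ w_\beta$ with $w_\beta\F(s)=s$, where $w_\beta$ is the minimal element. The group $\Hb$ has root system $\Phi_s$, and $\pi_0(\Hb_s)=\Gamma_s$. The Frobenius of $\Hb_s$, also written $\F$, preserves a Borel pair of $\Hb$ and acts on $\T$ by $w_\beta\F$ \cite[\S\S2.5, 5.9]{E}.

Let $k$ be the residue field of $\Lambda$. Our lattices and constructible complexes are defined over the integers of finite extensions of $\Q_\ell$, and we apply standard theorems there. A bimodule is regarded as a module for the product of the two groups. The Brauer quotient of $N$ at $Q$, taken over $k$, is denoted $N(Q)$.

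\section{Preliminaries}

\subsection{Clean elements}

\begin{lem}\label{lem:gamma}
The order of $\Gamma_s$ is prime to $\ell$.
\end{lem}
\begin{proof}
This is well known. Lift $s$ to an $\ell'$-element $\tilde s$ of a central extension of $\G^*$ with simply connected derived group. The map $w\mapsto w(\tilde s)\tilde s^{-1}$ embeds $\Gamma_s$ in the centre, and its values are $\ell'$-elements.
\end{proof}

Call $u\in\W$ \emph{clean} for $s$ if $u\Phi_s^+\subset\Phi^+$, that is, if $u$ is minimal in $u\W_s^\circ$. Then $u\Phi_s^+=\Phi_{us}^+$. Inverses and composable products of clean elements are clean.

\begin{lem}\label{lem:move}
If $\nu\in X_*(\T)_\Q$ is dominant for $\Phi_s^+$, there is a clean $u$ with $u\nu$ dominant for $\Phi^+$. If $\nu$ is close enough to a given $\Phi^+$-dominant $\lambda$, then $u\lambda=\lambda$. Each simple root of $\Phi_s$ is sent to a simple root of $\Phi$ by some clean element.
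\end{lem}
\begin{proof}
Choose $u$ making $\nu+\epsilon\rho^\vee$ dominant, for small $\epsilon>0$. This element is regular and $\Phi_s^+$-dominant, so $u$ is clean. For $\nu$ near $\lambda$, the element $u\lambda$ is dominant, hence equal to $\lambda$. For the last claim, take $\nu$ generic on the wall of the given root.
\end{proof}

\subsection{Twisted permutation lattices}\label{sec:lattices}

\begin{lem}[{Bouc \cite[\S6]{Bouc}}]\label{lem:bouc}
Let $E$ be a bounded complex of $\ell$-permutation lattices for a finite group. If $E(Q)$ has cohomology only in degree $0$ for every $\ell$-subgroup $Q$, then $E$ is homotopy equivalent to an $\ell$-permutation lattice in degree $0$.
\end{lem}

Let $Q$ be a finite $\ell$-group. Let $\cD(Q)$ be the group of \emph{dimension functions} $Q'\mapsto\dim V^{Q'}$, where $V$ is a virtual representation of $Q$ over $\overline{\mathbb F}_q$, or equivalently over $\mathbb C$. We use the same letter for a representation and its dimension function. Write $f\equiv f'$ if $f-f'\in2\cD(Q)+\Z$.

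A representation $V$ has a basis on which $Q$ acts by monomial matrices with entries in $\mu_n$, for some power $n>1$ of $\ell$. So $Q$ acts on the join $J$ of $\dim V$ copies of $\mu_n$, and $J^{Q'}$ is a join of $\dim V^{Q'}$ copies of $\mu_n$. Let $E_V$ be the augmented cochain complex of the barycentric subdivision of $J$, starting with $\Lambda$ in degree $0$. For $f=V-V'$ put $E_f=E_V\otimes E_{V'}^*$. This is a complex of permutation lattices, and $E_f(Q')$ has cohomology only in degree $f(Q')$. The cohomology of $E_f$ is a lattice $\mu(f)$ of rank prime to $\ell$. This is the usual link between dimension functions and the Dade group \cite{BoY}.

\begin{lem}\label{lem:mu}
If $f\equiv f'$, then for any choices $\mu(f)^*\otimes\mu(f')$ is a permutation lattice with a trivial summand. In particular $\mu(f)$ is an endopermutation lattice.
\end{lem}
\begin{proof}
Write $f'-f=2g+c$. The unit spheres of complex representations give a complex $S_g$ of permutation lattices whose cohomology is the trivial lattice $\Lambda$, and such that $S_g(Q')$ has cohomology only in degree $2g(Q')$. Apply Lemma \ref{lem:bouc} to $E_f^*\otimes E_{f'}\otimes S_g^*[c]$. A permutation lattice of rank prime to $\ell$ has a trivial summand.
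\end{proof}

A \emph{family} in a finite group $\Gamma$ is a nonempty set $\cX$ of $\ell$-subgroups, closed under conjugation and passage to subgroups. Suppose given $f_Q\in\cD(Q)$ for $Q\in\cX$, compatible up to $\equiv$ with restriction and conjugation.

\begin{defi}
$\cP(\Gamma,\cX,f)$ is the class of summands of finite sums of the lattices $\Ind_Q^\Gamma\mu(f_Q)$, $Q\in\cX$. We omit $f$ when $f=0$.
\end{defi}

By Lemma \ref{lem:mu} and the Mackey formula, this class depends only on $f$ up to $\equiv$. It is stable under duals, restriction and induction, so membership can be tested on a Sylow subgroup. If $g$ is a dimension function on an $\ell$-quotient of $\Gamma$, then $N\in\cP(\Gamma,\cX,f)$ if and only if $N\otimes\mu(g)\in\cP(\Gamma,\cX,f+g)$. Since $H^1$ vanishes on $\ell$-permutation lattices, $\Ext^1$ vanishes between any two members of the class.

Call a $Q$-lattice $A$ \emph{coflasque} if $H^1(Q',A)=0$ for all $Q'\le Q$ in $\cX$. The next lemma is classical \cite{CTS}.

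\begin{lem}\label{lem:coflasque}
Every $Q$-lattice $N$ fits in an exact sequence $0\to A\to P\to N\to0$ with $P\in\cP(Q,\cX)$ and $A$ coflasque. Moreover $N\in\cP(Q,\cX)$ if and only if $H^1(Q,A\otimes N)=0$ for every coflasque $A$.
\end{lem}
\begin{proof}
Choose $P$ with $P^{Q'}\to N^{Q'}$ surjective for all $Q'\in\cX$. Then the kernel is coflasque. In the second claim, necessity is Shapiro's lemma. Conversely, the vanishing splits the sequence just constructed for $N^*$.
\end{proof}

\begin{lem}\label{lem:cyclic}
Restriction embeds $\cD(Q)$ in the group of integer-valued functions on conjugacy classes of cyclic subgroups, with index a power of $\ell$. So for $\ell$ odd, $f\equiv0$ if and only if $f(1)-f(C)$ is even for every cyclic $C\le Q$.
\end{lem}
\begin{proof}
The values on cyclic subgroups determine the sum of the character over the generators of each cyclic subgroup. They therefore determine all values. For $C\neq1$ cyclic, let $\theta$ be a character of $C$ of order $\ell$. The dimension function of $\Ind_C^Q(1-\theta)$ vanishes on cyclic subgroups containing no conjugate of $C$, and takes the value $|N_Q(C):C|$ at $C$. Together with the regular representation, these functions form a triangular system whose diagonal entries are powers of $\ell$.
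\end{proof}

\subsection{The function $\sigma_\G$}\label{sec:sigma}

We use the following fact about signed permutations. Let $\Omega$ be a finite set with a fixed-point-free involution and a permutation $\varphi$ commuting with it. Let $\Pi$ be a \emph{polarization}, that is, a set of representatives for the involution. Then
\begin{equation}\label{eq:sign}
(-1)^{\#\{\omega\in\Pi\,:\,\varphi(\omega)\notin\Pi\}}=(-1)^{\#\{\omega\in\Pi\,:\,\varphi^{-1}(\omega)\notin\Pi\}}=\operatorname{sgn}(\varphi).
\end{equation}

Fix a polarization $\Sigma$, for inversion, of the roots of unity $z\neq\pm1$ of order prime to $p$. Call $z$ \emph{flipped} if $z\in\Sigma$ and $z^q\notin\Sigma$. For an $\ell$-subgroup $Q$ of $\Hb$ conjugate into $\Hb^\F$, define $\sigma_\G\in\cD(Q)$ as follows.
\begin{enumerate}
\item If $\ell=2$, it is the dimension function of the virtual representation of $\Hb$ with character $\sum e^\alpha$. The sum is over the $\alpha\in\Phi\setminus\Phi_s$ such that $\zeta(\alpha)$ is flipped. This character is $\W_s$-invariant.
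\item If $\ell$ is odd and $x\in Q$, conjugate $x$ to an element of $\T$, fixed by $w\F$ for some $w\in\beta$. Let $n(x)\in\{0,1\}$ be the parity of the number of $\alpha\in\Phi\setminus\Phi_s$ such that $\alpha(x)$ is flipped. By \eqref{eq:sign}, it is the parity of the permutation induced by $w\F$ on $\{\alpha\notin\Phi_s:\alpha(x)\ne1\}$. So it depends only on $\langle x\rangle$. By Lemma \ref{lem:cyclic}, for $m$ large there is a unique $\sigma_\G$ with $\sigma_\G(\langle x\rangle)=\ell^mn(x)$. We fix such an $m$, which does not matter up to $\equiv$.
\end{enumerate}
In both cases $\sigma_\G$ commutes with restriction. It is preserved by any isomorphism of subgroups which sends each element to an $\Hb_s$-conjugate. We pull it back to matching subgroups.

Let $\nu\in X_*(\T)_\Q$ have centralizers $\Lb\subset\G$ and $\Lb_\Hb\subset\Hb$. Let $w\in\beta$ be such that the permutation $\varphi$ of $\Phi$ induced by $w\F$ preserves the roots of $\Lb$. Let $\tau_\G$ be the subquotient of the $\Lb$-module $\Lie\G$ whose weights are the roots $\alpha$ with
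\begin{equation}\label{eq:tau}
\langle\alpha,\nu\rangle<0<\langle\varphi^{-1}\alpha,\nu\rangle .
\end{equation}
Define the representation $\tau_\Hb$ of $\Lb_\Hb$ in the same way.

\begin{prop}\label{prop:sigma}
On any subgroup of $\Lb^{\dot w\F}\times\Lb_\Hb^{\dot w\F}$ which is matching for $(\Lb,\Lb_\Hb)$, we have $\sigma_\G\equiv\sigma_\Lb+\tau_\G+\tau_\Hb$.
\end{prop}
\begin{proof}
Let $\Psi$ be the set of roots lying neither in $\Phi_s$ nor in $\Lb$. Since the subgroup is matching, $\tau_\G-\tau_\Hb$ can be computed from the virtual representation of $\Lb_\Hb$ whose weights are the $\alpha\in\Psi$ satisfying \eqref{eq:tau}.

Let $\ell=2$, so that $s$ has odd order. Let $\Omega$ be the set of pairs $(\alpha|_{Z(\Lb)^\circ},\zeta(\alpha))$ for $\alpha\in\Psi$. It carries the involution $\alpha\mapsto-\alpha$ and the permutation $\varphi$, and $\zeta(\varphi^{-1}\alpha)=\zeta(\alpha)^q$. The roots above $\omega\in\Omega$ are the weights of a virtual representation of $\Lb_\Hb$. Let $d_\omega$ be its dimension function. The involution and $\varphi$ replace this representation by its dual and by a Galois conjugate, so they preserve $d_\omega$. Both $\tau_\G-\tau_\Hb$ and $\sigma_\G-\sigma_\Lb$ have the form $\sum d_\omega$, summed over the $\omega\in\Pi$ with $\varphi^{-1}\omega\notin\Pi$. The polarization $\Pi$ is given by $\langle\alpha,\nu\rangle<0$ in the first case and by $\zeta(\alpha)\in\Sigma$ in the second. Apply \eqref{eq:sign} on each orbit of the group generated by $\varphi$ and the involution.

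Let $\ell$ be odd. By Lemma \ref{lem:cyclic} it suffices to treat a cyclic group $\langle x\rangle$. Multiplying $w$ by an element of the Weyl group of $\Lb_\Hb$ does not change \eqref{eq:tau}. So we may assume $x\in\T^{w\F}$. Now apply \eqref{eq:sign} to $\{\alpha\in\Psi:\alpha(x)\neq1\}$, polarized first by $\langle\alpha,\nu\rangle<0$ and then by $\alpha(x)\in\Sigma$.
\end{proof}

\section{Free monodromic Hecke categories}\label{sec:hecke}

\subsection{Recollections}

Let $\HH^\G=\bigoplus\HH_{[s,s']}$ be the free monodromic Hecke category. Let $\HH^{\Hb}\subset\HH^{\Hb_s}$ be the unipotent Hecke categories of $\Hb$ and $\Hb_s$. Let $\R$ be the completed group algebra of $X_*(\T)\otimes\Z_\ell$ over $\Lambda$. It is a local domain on which $\W$ acts faithfully. Write $\R_w$ for the bimodule $\R$ twisted by $w$. The following facts hold for all $\ell$ \cite[\S\S3.1--3.3, 3.5.1, 3.5.5]{E}. We omit the monodromy labels.

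\begin{enumerate}
\item[(H1)] The standard objects $\Delta_w$ multiply when lengths add, and the costandard object $\nabla_{w^{-1}}$ is inverse to $\Delta_w$. We have $\End(\Delta_w)=\R$, and $\Hom(\Delta_w,\nabla_{w'})=0$ for $w\ne w'$. If $u$ is clean, then $\Delta_u\cong\nabla_u$, and convolution with $\Delta_u$ translates the index of any standard or costandard object by $u$.
\item[(H2)] If $\alpha$ is a simple root with $\zeta(\alpha)\neq1$, then $s_\alpha$ is clean. If $\zeta(\alpha)=1$, there is an exact sequence
$$0\to\Delta_{s_\alpha}\to\nabla_{s_\alpha}\to\Delta_1/(e^{\alpha^\vee}-1)\to0,$$
and the fibre product $\cT_\alpha$ of $\nabla_{s_\alpha}$ and $\Delta_1$ over the last term is tilting. This is the rank one calculation of \cite[Appendix C]{BY}.
\item[(H3)] The tilting objects form a Karoubian additive monoidal category, generated by the $\cT_\alpha$ and the clean $\Delta_u$. The Hecke category is $\Ind\mathrm K^b$ of this category.
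\item[(H4)] For connected $\G$, the Whittaker category is a right $\HH^\G$-module. Restriction to $\T$ identifies it with $\bigoplus_s\DD(\R)$. Both $\Delta_w$ and $\nabla_w$ act on it by $\R_w$.
\end{enumerate}

\subsection{Soergel realization}

A continuous endofunctor of $\DD(\R)$ is a complex of bimodules. So the action in (H4) is a monoidal functor $\V$ from $\HH^\G$ to complexes of $\R$-bimodules. By adjunction it is the functor $\V$ of \cite[\S3.5]{E}. Up to isomorphism it does not depend on the pinning. It restricts to the functor $\V$ of any standard Levi subgroup, because restriction from $\G/\U$ to $\Pb/\U$ identifies the two Whittaker modules. Since $\F$ preserves the Whittaker datum, $\V$ intertwines $\F$ with the twist of bimodules by $\F$.

We need the same structure for $\Hb_s$. Fix an $\F$-stable pinning of $\Hb$. Its stabilizer in $\Hb_s$ is a locally finite extension of $\Gamma_s$ by $Z(\Hb)$. Choose a finite $\F$-stable subgroup of it which surjects onto $\Gamma_s$. By Lemma \ref{lem:gamma}, this subgroup has a normal Sylow $\ell$-subgroup contained in $Z(\Hb)$. Let $\tilde\Gamma$ be a complement.

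Consider the unipotent free monodromic sheaves on $\Hb_s/\U_\Hb$ which are equivariant for $\tilde\Gamma\ltimes\U_\Hb^-$ against the generic character. They are supported on the $\tilde\Gamma$-translates of the big cell. So they are the unipotent free monodromic sheaves on $(\tilde\Gamma\cap\T)\backslash\T$. As $\tilde\Gamma$ is an $\ell'$-group, they form the category $\DD(\R)$. We get a monoidal functor $\V$ on $\HH^{\Hb_s}$ which extends that of $\HH^\Hb$ and satisfies (H4).

By Schur--Zassenhaus, $\F(\tilde\Gamma)$ is conjugate to $\tilde\Gamma$ by some $z\in Z(\Hb)$. Left translation by $z$ identifies the two corresponding module categories. Hence $\V$ intertwines the Frobenius of $\Hb_s$ with the twist by $w_\beta\F$.

Put $B_\alpha=\{(a,b)\in\R\oplus\R_{s_\alpha}: a\equiv b\bmod(e^{\alpha^\vee}-1)\}$.

\begin{prop}\label{prop:V}
On the tilting objects of $\HH_{[s,s']}$ or of $\HH^{\Hb_s}$, the functor $\V$ takes values in ordinary bimodules and is fully faithful. Moreover $\V(\cT_\alpha)\cong B_\alpha$.
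\end{prop}
\begin{proof}
By (H4), $\V$ sends a tilting object to a bimodule filtered by the $\R_w$. By (H2), $\V(\cT_\alpha)$ is the fibre product of two surjections from $\R$ and $\R_{s_\alpha}$ onto $\R/(e^{\alpha^\vee}-1)$. Units lift along these maps, so it is isomorphic to $B_\alpha$.

Tilting objects are extensions of invertible objects, hence dualizable. Their duals are tilting by (H1). A monoidal functor preserves duals. It therefore suffices to show that $\Hom(\Delta_1,\cT)\to\Hom(\R,\V\cT)$ is bijective for $\cT$ tilting. The costandard filtration gives an exact sequence $0\to\Delta_1^m\to\cT\to\cT'\to0$ in which $\cT'$ is filtered by the $\nabla_w$ with $w\neq1$. For such $w$ we have $\Hom(\Delta_1,\nabla_w)=0$. We also have $\Hom(\R,\R_w)=0$, because $w$ acts nontrivially on the domain $\R$. So both sides are $\R^m$.
\end{proof}

\begin{rque}
For $\mathrm{SL}_2$ and $\ell=2$, the bimodule $\R\otimes_{\R^{s_\alpha}}\R$ is defined by a congruence modulo $e^{2\alpha^\vee}-1$ and is not isomorphic to $B_\alpha$. So the bimodules used in \cite{E} must be changed at torsion primes.
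\end{rque}

\subsection{Endoscopy}

\begin{thm}\label{thm:hecke}
For every $\ell\neq p$ there is a monoidal equivalence $\EE:\HH^{\Hb_s}\to\HH_{[s,s]}$ with $\V\EE\cong\V$. It sends $\Delta_w$ to $\Delta_w$ and $\nabla_w$ to $\nabla_w$ for $w\in\W_s$. There is an isomorphism of monoidal functors $\EE\circ\F\cong\Ad(\Delta_{w_\beta})\circ\F\circ\EE$.
\end{thm}
\begin{proof}
Let $\mathcal S$ be the Karoubian additive monoidal category of bimodules generated by the $B_\alpha$, for $\alpha$ simple in $\Phi_s$, and the $\R_u$, for $u\in\W_s$ clean. By (H3), it is the image of the tilting objects of $\HH^{\Hb_s}$.

It is also the image of the tilting objects of $\HH_{[s,s]}$. Indeed $\R_u\otimes B_\alpha\cong B_{u\alpha}\otimes\R_u$. So in a product of generators of $\HH^\G$ we can move the clean factors to the right, and this puts its image in $\mathcal S$. Conversely, for $\alpha$ simple in $\Phi_s$, choose a clean $u$ with $u\alpha$ simple in $\Phi$ (Lemma \ref{lem:move}). Then $B_\alpha\cong\V(\Delta_u^{-1}*\cT_{u\alpha}*\Delta_u)$. Proposition \ref{prop:V} and (H3) now give $\EE$. Both Frobenius functors become the twist of $\mathcal S$ by $w_\beta\F$, which gives the last assertion.

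For $\alpha$ simple in $\Phi_s$, the object $\Delta_{s_\alpha}$ corresponds on both sides to the complex $B_\alpha\to\R$. For $u$ clean, $\Delta_u$ corresponds to $\R_u$. For general $w\in\W_s$, factor $\Delta_w\in\HH^\G$ along a reduced expression and move the clean factors to the right. What remains is a product of $\#\{\alpha\in\Phi_s^+:w^{-1}\alpha<0\}$ objects $\Delta_{s_\alpha}$ with $\alpha$ simple in $\Phi_s$, followed by a clean object. This is a reduced expression for $\Hb_s$. So $\EE$ preserves standard objects, and hence their inverses.
\end{proof}

\subsection{Automorphisms of the identity}

The Frobenius structure on $\EE$ is not unique. The next lemma controls the ambiguity.

\begin{lem}\label{lem:rigid}
A monoidal automorphism $c$ of the identity functor of $\HH^\Hb$ is determined by the units $c_w\in\R^\times$ through which it acts on the $\Delta_w$. There are $u\in\R^\times$ and a coweight $\lambda$ of $\Hb$ such that $c_w=e^{\lambda-w\lambda}\,u/w(u)$ for all $w$.
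\end{lem}
\begin{proof}
By naturality, $c$ acts on $\nabla_w$ by $c_w$, and on $B_\alpha$ by $(1,c_{s_\alpha})$. This proves the first claim. It also shows that $c_{s_\alpha}\equiv1\bmod(e^{\alpha^\vee}-1)$ for $\alpha$ simple. By (H1), $c_{ww'}=c_w\,w(c_{w'})$. Conjugating, the congruence holds for all roots $\alpha$.

Let $P^\vee$ be the coweight lattice and $\tilde\R$ the completed group algebra of $X_*(\T)+P^\vee$. The ring $\tilde\R$ is local, and is a finite direct sum of $\W_s^\circ$-stable subspaces $e^\lambda\R$ with $\lambda\in P^\vee$. Put $\delta=\prod_{\alpha\in\Phi_s^+}(1-e^{-\alpha^\vee})$ and
$$\partial(f)=\sum_{w\in\W_s^\circ}c_w\,w(f/\delta)\qquad(f\in\tilde\R).$$
In $\delta\,\partial(f)$, the terms for $w$ and $s_\alpha w$ cancel modulo $1-e^{-\alpha^\vee}$. These factors of $\delta$ are pairwise coprime, so $\partial(f)\in\tilde\R$. Clearly $c_w\,w(\partial f)=\partial f$.

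There are $a_i,b_i\in\Z[P^\vee]$ such that $\sum a_i\,w(b_i)$ equals $\delta$ for $w=1$ and $0$ otherwise. This expresses the class of a point in the equivariant $K$-theory of the flag variety of a simply connected group in terms of line bundles \cite[Theorem 4.4]{KK}. Then $\sum a_i\,\partial(b_i)=1$. So some $\partial(b_i)$ is a unit, and so is one of its components $e^\lambda u$. This component satisfies $c_w\,w(e^\lambda u)=e^\lambda u$.
\end{proof}

\section{Parabolic character sheaves}\label{sec:pcs}

In this section $\G$ is any connected reductive group. The results will be applied to both $\G$ and $\Hb$.

\subsection{Lusztig strata}\label{sec:strata}

For a dominant $\lambda\in X_*(\T)_\Q$, let $\Pb_\lambda=\Lb_\lambda\U_\lambda$ be the associated parabolic subgroup and put $Y_\lambda=\G/\Pb_\lambda$. The horocycle correspondence is
$$\cZ_\lambda:=\frac{\U_\lambda\backslash\G/\F(\U_\lambda)}{\Ad_\F\Lb_\lambda}\xleftarrow{\ b\ }\G^\F\backslash Y_\lambda\longrightarrow\mathrm{pt}/\G^\F .$$
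The map $b$ is smooth and surjective, and $\ch(\cK)=\RG(Y_\lambda,b^*\cK)$. We call $\cK$ perverse if $b^*\cK$ is perverse on $Y_\lambda$, and we usually drop $b^*$. For $\Pb_\nu\subset\Pb_\lambda$ there is a similar functor $\ch_{\nu,\lambda}:\DD(\cZ_\nu)\to\DD(\cZ_\lambda)$.

We recall the stratification of \cite{Lus} and \cite[\S4.2]{E}. Let $w\in\W$, and let $\varphi$ be the automorphism of finite order $r$ of $X_*(\T)_\Q$ induced by $w\F$. For small $\epsilon>0$ put
\begin{equation}\label{eq:nu}
\nu=\lambda+\epsilon\varphi(\lambda)+\dots+\epsilon^{r-1}\varphi^{r-1}(\lambda).
\end{equation}
The partial sums define Lusztig's sequence of parabolic subgroups at the point $\dot w$. The group $\Lb_\nu\subset\Lb_\lambda$ is stable under $\dot w\F$. If $\nu$ is dominant, the Deligne--Lusztig variety
$$\{g\Pb_\nu: g^{-1}\F(g)\in\Pb_\nu\dot w\F(\Pb_\nu)\}$$
maps isomorphically onto the preimage $Y_t\subset Y_\lambda$ of a stratum $t=(\lambda,w)$ of $\cZ_\lambda$. Every stratum arises in this way. The stratum $t$ is the classifying stack of an extension of $S_t=\Lb_\nu^{\dot w\F}$ by a connected unipotent group.

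A representation $N$ of $S_t$ defines a local system $\cN$ on $Y_t$. Let $\Delta_t(N)$ and $\nabla_t(N)$ be the $!$- and $*$-extensions of $\cN[\dim Y_t]$ to $\cZ_\lambda$. The stratum $t'=(\nu,w)$ of $\cZ_\nu$ is a single double coset. By base change,
\begin{equation}\label{eq:trans}
\Delta_t\cong\ch_{\nu,\lambda}\Delta_{t'},\qquad\nabla_t\cong\ch_{\nu,\lambda}\nabla_{t'}.
\end{equation}

The variety $Y_t$ is smooth, and it is affine. Indeed it is the image, under a finite map, of the Deligne--Lusztig variety in $\G/\B$ attached to the minimal element of $\W_{\Lb_\nu}w$. That variety is affine by \cite[9.7]{DL} for $q$ large, and by \cite{BHL} for all $q$. The same input is used in \cite[\S5.11]{E}.

Let $\tau_t$ be the representation of $\Lb_\nu$ with weights \eqref{eq:tau}.

\begin{lem}\label{lem:stab}
Let $Q\subset\G^\F$ be an $\ell$-subgroup fixing $y\in Y_t$. There is $g\in\G$ such that $g^{-1}Qg\subset S_t$, and such that conjugation by $g$ identifies $\cN_y$ with $N$ and the tangent space $T_yY_t$ with $\tau_t$. For a suitable $y$ and $g$, the whole group $gS_tg^{-1}$ lies in $\G^\F$ and fixes $y$.
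\end{lem}
\begin{proof}
Put $\mathbf V={}^{\dot w}\F(\U_\nu)$. Then $Y_t$ is the quotient of $\{g:g^{-1}\F(g)\in\mathbf V\dot w\}$ by $S_t\ltimes(\U_\nu\cap\mathbf V)$. By Schur--Zassenhaus, $y$ has a representative $g$ with $g^{-1}Qg\subset S_t$. Since $d\F=0$, the tangent space at $y$ is $\Lie\mathbf V/\Lie(\U_\nu\cap\mathbf V)=\tau_t$. For the last claim, take $g^{-1}\F(g)=\dot w$.
\end{proof}

\subsection{Perverse group cohomology}

We use the standard perverse $t$-structure and the following facts \cite[4.1]{BBD}, \cite[\S4]{Ill}. For an affine immersion $j$, the functors $j_!$ and $j_*$ are $t$-exact. On an affine variety, $\RG$ is right $t$-exact and $\RG_c$ is left $t$-exact. Vanishing cycles, suitably shifted, are $t$-exact. The left exactness statements over $\Lambda$ follow from those over $k$ by treating torsion and torsion-free perverse sheaves separately.

Let a finite $\ell$-group $Q$ act on a quasi-projective variety $X$, and let $\pi:X\to X/Q$ be the map to the quotient variety. For an equivariant perverse sheaf $\cK$, the complex $\RG(Q,\pi_*\cK)$ on $X/Q$ lies in perverse degrees $\geq0$. Put
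$$h^i(\cK)={}^pH^i\,\RG(Q,\pi_*\cK).$$
Short exact sequences give long exact sequences of the $h^i$. The $h^i$ commute with $j_!$ and $j_*$ for equivariant affine immersions $j$.

\begin{prop}\label{prop:local}
Let $X$ be smooth of pure dimension $d$, and let $\cN$ be an equivariant local system of lattices on $X$. Then $h^1(\cN[d])=0$ if and only if $H^1(Q_x,\cN_x\otimes\mu(T_xX))=0$ for all $x\in X$.
\end{prop}
\begin{proof}
The sheaf $h^1$ can be computed on the strict henselization at the image of $x$. By Shapiro's lemma we may replace $Q$ by $Q_x$. Since $|Q|$ is prime to $p$, we may then replace $X$ by $V=T_xX$, and $\cN$ by the constant sheaf $N=\cN_x$. Write $V=V^Q\oplus V'$. Up to shift, the sheaf $h^1$ for $V$ is pulled back from the one for $V'$. Also $\mu(V)$ is a sum of copies of $\mu(V')$. So we may assume $V^Q=0$. The case $V=0$ is clear.

In a monomial basis as in Section \ref{sec:lattices}, the function $f=\sum x_i^n$ is $Q$-invariant and has $0$ as its only critical point. Its vanishing cycles at $0$ are the reduced cohomology of the Fermat hypersurface $f=1$, and this is $\mu(V)$. Indeed, over $\mathbb C$ the hypersurface retracts equivariantly onto the join $J$ \cite{Pham}. Over $\Z[1/\ell]$ it has a smooth compactification with smooth boundary, so the result holds in characteristic $p$.

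The function $f$ descends to $V/Q$. The functor $\phi_f$ of vanishing cycles is $t$-exact and commutes with $\pi_*$ and $\RG(Q,-)$. Hence
$$\phi_f(h^1)_0=H^1(Q,N\otimes\mu(V)).$$
This proves necessity. For sufficiency, induct on the order of the stabilizer. All points of $V\setminus\{0\}$ have smaller stabilizer, so $h^1$ is supported at $0$. It is then equal to $\phi_f(h^1)$, which vanishes.
\end{proof}

\subsection{Admissible tilting sheaves}\label{sec:adm}

Fix a finite $\ell$-group $D$ and a conjugation-invariant subset of $\G\times D$ containing the identity. Let $\cX$ denote the family of finite $\ell$-subgroups contained in this subset. We work on $\cZ_\lambda\times\mathrm{pt}/D$, and we let $D$ act trivially on $Y_\lambda$.

\begin{defi}
An $S_t\times D$-lattice is \emph{admissible} if it lies in $\cP(S_t\times D,\cX,\tau_t)$. A sheaf is \emph{admissible tilting} if it is an iterated extension of objects $\Delta_t(N)$ with $N$ admissible, and also an iterated extension of objects $\nabla_t(N)$ with $N$ admissible.
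\end{defi}

\begin{lem}\label{lem:h1}
Let $N$ be an $S_t\times D$-lattice, $Q$ an $\ell$-subgroup of $\G^\F\times D$, and $A$ a $Q$-lattice. Then $h^1(A\otimes\Delta_tN)=h^1(A\otimes\nabla_tN)=0$ in each of the following cases:
\begin{enumerate}
\item $N$ is admissible and $A$ is coflasque;
\item $\Ext^1(N',N)=0$ for all admissible $N'$, and $A\in\cP(Q,\cX)$.
\end{enumerate}
Conversely, let $Q$ be a Sylow subgroup of $gS_tg^{-1}\times D$, with $g$ as in the last claim of Lemma \ref{lem:stab}. If $h^1(A\otimes\cN[\dim Y_t])=0$ for all coflasque $A$, then $N$ is admissible.
\end{lem}
\begin{proof}
By Proposition \ref{prop:local} and Lemma \ref{lem:stab}, the vanishing of $h^1$ amounts to that of the groups $H^1(Q_y,A\otimes N\otimes\mu(\tau_t))$. Case (i) and the converse follow from Lemma \ref{lem:coflasque}. In case (ii), such a group is a sum of groups $\Ext^1(\Ind_{Q'}^{S_t\times D}\mu(\tau_t)^*,N)$ with $Q'\in\cX$, and these vanish.
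\end{proof}

\begin{thm}\label{thm:sections}
If $\cT$ is admissible tilting, then $\ch(\cT)$ is a lattice in degree $0$ and belongs to $\cP(\G^\F\times D,\cX)$.
\end{thm}
\begin{proof}
Put $U=\ch(\cT)$. Since the $Y_t$ are affine, the $\nabla$-filtration shows that $U$ lies in degrees $\le0$. The $\Delta$-filtration shows that $U\otimes^Lk$ lies in degrees $\geq0$. So $U$ is a lattice.

Let $Q$ be a Sylow subgroup of $\G^\F\times D$ and $A$ a coflasque $Q$-lattice. By Lemma \ref{lem:coflasque}, we must show that $H^1(Q,A\otimes U)=0$. This group is $H^1(Y_\lambda/Q,\cK)$, where $\cK=\RG(Q,\pi_*(A\otimes\cT))$.

By Lemma \ref{lem:h1}(i), $h^1(A\otimes-)$ vanishes on all the subquotients of both filtrations. So there is a triangle
$${}^pH^0\cK\to\cK\to{}^p\tau^{\geq2}\cK,$$
and both of its outer terms inherit both filtrations. Using the $\nabla$-filtration, ${}^pH^0\cK$ is an iterated extension of $*$-extensions of perverse sheaves on the affine varieties $Y_t/Q$. So its cohomology lies in degrees $\le0$. Using the $\Delta$-filtration, ${}^p\tau^{\geq2}\cK$ is an iterated extension of $!$-extensions of complexes in perverse degrees $\geq2$ on the same varieties. So its cohomology lies in degrees $\geq2$. Hence $H^1(Y_\lambda/Q,\cK)=0$.
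\end{proof}

The next proof begins with Ringel's universal extensions \cite{Rin}. The additional point is to show that the costalks are admissible.

\begin{thm}\label{thm:exist}
For every stratum $t$ and every admissible $N$, there is an admissible tilting sheaf which is supported on the closure of $t$ and restricts to $\cN[\dim Y_t]$ on $t$.
\end{thm}
\begin{proof}
We extend over the closure of $t$ one stratum at a time. Let $j$ be the inclusion of the open part on which an admissible tilting sheaf $\cT'$ has been built. Let $i$ be the inclusion of the next stratum, which is closed in the union. We identify lattices with the corresponding perverse sheaves on this stratum.

The sheaves $j_!\cT'$ and $j_*\cT'$ are perverse and torsion-free, by the two filtrations. So $E=i^!j_!\cT'$ has cohomology only in degrees $0$ and $1$, and $H^0(E)$ is a lattice. Choose an admissible $N_1$ and a map $N_1\to E[1]$ through which every map from an admissible lattice to $E[1]$ factors. This is possible because there are finitely many indecomposable admissible lattices.

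Let $\cT$ be the cone of $i_*N_1[-1]\to j_!\cT'$, and put $N_2=i^!\cT$. We have triangles
$$j_!\cT'\to\cT\to i_*N_1,\qquad i_*N_2\to\cT\to j_*\cT',\qquad E\to N_2\to N_1 .$$
Free modules are admissible, so $N_1\to H^1(E)$ is onto and $N_2$ is a lattice. For admissible $N'$ we have $\Ext^1(N',N_1)=0$. By the choice of $N_1$, it follows that $\Ext^1(N',N_2)=0$. It remains to show that $N_2$ is admissible.

Take $Q$ as in the converse part of Lemma \ref{lem:h1}, and let $A$ be coflasque. By Lemma \ref{lem:coflasque}, choose an exact sequence $0\to A'\to P\to A\to0$ with $P\in\cP(Q,\cX)$ and $A'$ coflasque. Consider
$$h^0(P\otimes\cT)\to h^0(P\otimes j_*\cT')\to h^0(A\otimes j_*\cT').$$
The first map is onto because $h^1(P\otimes i_*N_2)=0$, by Lemma \ref{lem:h1}(ii). The second is onto because $h^1(A'\otimes j_*\cT')=0$, by Lemma \ref{lem:h1}(i). Hence $h^0(A\otimes\cT)\to h^0(A\otimes j_*\cT')$ is onto.

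Finally $h^1(A\otimes\cT)=0$, by the first triangle and Lemma \ref{lem:h1}(i). The second triangle now gives $h^1(A\otimes i_*N_2)=0$. So $N_2$ is admissible.
\end{proof}

\subsection{Generation of blocks}

We now apply this to $\Hb$. For an $\ell$-subgroup $D\subset\Hb^\F$, admissibility refers to the set of pairs $(h,x)\in\Hb\times D$ with $h$ conjugate to $x$ in $\Hb$. Recall that $\ell$ is \emph{very good} for a simple group if it is good and does not divide the order of the fundamental group of the root system.

\begin{prop}\label{prop:gen}
Suppose that $\ell$ is very good for some simple factor of $\Hb$. Let $b$ be a block idempotent of $\Lambda\Hb^\F$ with defect group $D$. Then there are a non-central $\lambda$ and an admissible tilting sheaf $\cT$ on $\cZ^\Hb_\lambda\times\mathrm{pt}/D$ such that
\begin{equation}\label{eq:gen}
\text{the bimodule $\Lambda\Hb^\F b$ is a summand of }\Ind_{\Hb^\F\times D}^{\Hb^\F\times\Hb^\F}\ch(\cT).
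\end{equation}
\end{prop}
\begin{proof}
Let $\Hb_1$ be the product of the simple factors for which $\ell$ is very good, and let $\mathbf C$ be its connected centralizer. Then $\Hb=\Hb_1\mathbf C$, and $\Hb_1\cap\mathbf C$ is a central $\ell'$-group. So $D$ has a well-defined projection $D_1\subset\Hb_1^\F$. Write $\Delta D$ for the diagonal subgroup of $\Hb^\F\times D$.

\emph{Case $D_1=1$.} Let $\B_1$ be the standard Borel subgroup of $\Hb_1$ and take $\Pb_\lambda=\B_1\mathbf C$. Apply Theorems \ref{thm:sections} and \ref{thm:exist} to $(\Hb_1,\B_1)$ with trivial auxiliary group. This gives tilting sheaves $\cT_1$ with projective stalks and costalks, for which $\ch(\cT_1)$ is projective. By induction on the strata, the $\ch(\cT_1)$ generate all the Deligne--Lusztig complexes of $\Hb_1$. So they generate all perfect complexes \cite[Th\'eor\`eme A]{BR}. Hence $\Lambda\Hb_1^\F$ is a summand of $\ch(\cT_1)$ for a suitable $\cT_1$; compare \cite{E2}.

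The homomorphism $\Hb_1\times D\to\Hb\times D$, $(h,x)\mapsto(hx,x)$, induces a finite \'etale map between the horocycle stacks times $\mathrm{pt}/D$. On the common flag variety, direct image along this map is induction from $\Hb_1^\F\times D$. Let $\cT$ be the direct image of $\cT_1$, with $D$ acting trivially on $\cT_1$. Its stalks and costalks are summands of lattices induced from the trivial lattice of $\Delta D$, and $D$ acts trivially on each $\tau_t$. So $\cT$ is admissible tilting. The lattice $\ch(\cT)$ has $\Lambda\Hb^\F$ as a summand. This gives \eqref{eq:gen}, because $D$ is a defect group.

\emph{Case $D_1\neq1$.} The group $Z(D_1)$ centralizes $D$ and is normal in $N_{\Hb^\F}(D)$. A defect group is the largest normal $\ell$-subgroup of its normalizer, so $Z(D_1)\subset Z(D)$. Let $Z\subset Z(D_1)$ have order $\ell$. Since $\ell$ is very good for $\Hb_1$, the centralizer $\Lb$ of $Z$ in $\Hb$ is a proper $\F$-stable Levi subgroup \cite[13.16]{CE}. It contains $D$.

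Let $y\in Y_\lambda$ be a parabolic subgroup with Levi factor $\Lb$. Its stratum $t$ has $S_t\cong\Lb^\F$. Put $d=\dim Y_t$. Let $\cT$ be given by Theorem \ref{thm:exist} for
$$N=\Ind_{\Delta D}^{\Lb^\F\times D}\mu(\tau_t)\cong\Lambda\Lb^\F\otimes\mu(\tau_t|_D).$$
By Theorem \ref{thm:sections}, $U=\ch(\cT)$ is an $\ell$-permutation lattice. So $U(\Delta Z)=\hat H^0(\Delta Z,U)\otimes k$.

The group $Z$ has no nonzero fixed vector in $T_yY_\lambda$, so $y$ is an isolated point of $Y_\lambda^Z$. Tate cohomology can be computed on the fixed locus. Hence $\hat H^0(\Delta Z,U)$ has the $\Lb^\F\times D$-summand
$$\hat H^0(\Delta Z,N[d])=\Lambda\Lb^\F\otimes\hat H^d(Z,\mu(\tau_t)).$$
The group $Z$ acts freely on the join defining $\mu(\tau_t)$. So $\hat H^d(Z,\mu(\tau_t))\cong\hat H^{-d}(Z,\mu(\tau_t))\cong\Lambda/\ell$. Thus $k\Lb^\F$ is a summand of $U(\Delta Z)$, and $kC_{\Hb^\F}(D)$ is a summand of $U(\Delta D)$. In particular $(bU)(\Delta D)\neq0$.

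The vertices of $U$ embed in $D$. So $bU$ has an indecomposable trivial source summand with vertex $\Delta D$. This summand is $\Lambda\Hb^\F i$ for a source idempotent $i$ of $b$. Since $\Lambda\Hb^\F b$ is a summand of $\Lambda\Hb^\F i\otimes_{\Lambda D}i\Lambda\Hb^\F$ \cite[\S6.4]{Lin}, we get \eqref{eq:gen}.
\end{proof}

\section{Jordan decomposition}\label{sec:jordan}

\subsection{Recollections on traces}

We use the following results of \cite{E1} and \cite[\S\S5.1--5.7, Appendix A]{E}. None of them restricts $\ell$. Let $\Lb=\Lb_\lambda$, and let $\HH^\G_\F$ be the bimodule $\HH^\G$ with right action twisted by $\F$.
\begin{enumerate}
\item[(T1)] The trace of $\HH^\G_\F$ over $\HH^\Lb$ is $\DD(\cZ_\lambda)$. The unipotent Hecke categories give the unipotent direct summand. For $\Pb_\nu\subset\Pb_\lambda$, the inclusion $\HH^{\Lb_\nu}\subset\HH^\Lb$ induces $\ch_{\nu,\lambda}$. (In \cite{E} this is stated for $\Pb_\lambda=\G$. The general case is Theorem A.4.2 there, applied to $\Lb$ acting on $\U_\lambda\backslash\G/\F(\U_\lambda)$.)
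\item[(T2)] Let $v$ be minimal in $\W_\Lb v$, with $\dot v\F(\Lb)=\Lb$, and put $t=(\lambda,v)$. The sub-bimodule generated by the $\Delta_w$, $w\in\W_\Lb v$, is $\HH^\Lb_{\dot v\F}*\Delta_v$. Its inclusion induces $\Delta_t$ on traces. The images of $\Delta_t$ and $\nabla_t$ are generated by the $\tr(\Delta_w)$ and by the $\tr(\nabla_w)$ respectively, for $w\in\W_\Lb v$.
\item[(T3)] The map on traces induced by the inclusion of the blocks indexed by $(s,\beta)$ is unchanged under $\F$-twisted conjugation by $\Delta_u$, for $u\in\W_\Lb$ clean.
\item[(T4)] The trace of $\HH_{[s,\F s]}$ over $\HH_{[s,s]}$ is the geometric series of $s$. Its summand $\DD(\Lambda\G^\F e_s)$ is generated by the $\tr(\Delta_w)$, $w\in\beta$. The trace of $\F$ on $\HH^{\Hb_s}$ is the unipotent part of $\DD(\Hb_s/\Ad_\F\Hb_s)$. Its summand $\DD(\Lambda\Hb_s^\F e_1)$ is generated by the $\tr(\Delta_x)$, $x\in\W_s^\circ$. The inclusion $\HH^\Hb\subset\HH^{\Hb_s}$ induces $\Ind_{\Hb^\F}^{\Hb_s^\F}$.
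\end{enumerate}
For $\Lb=\G$, the object $\tr(\Delta_w)$ is the summand of the Deligne--Lusztig complex $\RG_c(Y(\dot w),\Lambda)$ cut out by the block of $\T^{w\F}$ attached to $s$, shifted by the length of $w$.

Our induction will not preserve a chosen Frobenius structure on $\EE$, so we allow all of them.

\begin{defi}
Use $\EE$ to view the block $\HH^\beta_{[s,\F s]}$ of $\HH^\G_\F$ as an $\HH^\Hb$-bimodule. A \emph{transfer datum} is an equivalence of bimodules $\HH^\Hb_\F\to\HH^\beta_{[s,\F s]}$ sending $\Delta_1$ to $\Delta_{w_\beta}$.
\end{defi}

Theorem \ref{thm:hecke} provides a transfer datum. So does the equivalence of \cite{E}, when it is defined. A transfer datum sends $\Delta_x$ to $\Delta_{xw_\beta}$ and $\nabla_x$ to $\nabla_{xw_\beta}$. By (T1) it induces functors
$$\II:\DD(\Lambda\Hb^\F e_1)\to\DD(\Lambda\G^\F),\qquad\II_\lambda:\DD^{\mathrm{unip}}(\cZ^\Hb_\lambda)\to\DD(\cZ^\G_\lambda)$$
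for $\lambda$ dominant. They commute with $\tr$, $\ch$ and $\ch_{\nu,\lambda}$. They extend formally to objects with an action of a finite group.

Let $u$ be clean. Since $\V(\Delta_u)\cong\R_u$, conjugation by $\Delta_u$ turns a transfer datum for $s$ into one for $us$, with the torus of $\Hb$ identified with $\T$ through $u$. We call this \emph{moving $s$ by $u$}. It does not change $\sigma_\G$ or the matching relation. By (T3) it does not change $\II$, nor $\II_\lambda$ if $u\lambda=\lambda$.

\subsection{Compatibility with the strata}

Let $\lambda$ be dominant for $\G$, and let $t=(\lambda,x)$ be a stratum of $\cZ^\Hb_\lambda$. Put $w=xw_\beta$. The cocharacter $\nu$ of \eqref{eq:nu} is the same for $(\Hb,x)$ and for $(\G,w)$. By Lemma \ref{lem:move}, after moving $s$ by an element fixing $\lambda$, we may assume that $\nu$ is dominant for $\G$. Then $t^\G=(\lambda,w)$ is a stratum of $\cZ_\lambda^\G$. Let $\Lb$ and $\Lb_\Hb$ be the centralizers of $\nu$ in $\G$ and $\Hb$.

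\begin{prop}\label{prop:strata}
There is a transfer datum for $(\Lb,s)$, whose functor $\II^\Lb:\DD(\Lambda S_te_1)\to\DD(\Lambda S_{t^\G})$ satisfies
$$\II_\lambda\Delta_t\cong\Delta_{t^\G}\II^\Lb,\qquad\II_\lambda\nabla_t\cong\nabla_{t^\G}\II^\Lb .$$
\end{prop}
\begin{proof}
By \eqref{eq:trans} we may assume $\lambda=\nu$. We may take $x$ minimal in $\W_{\Lb_\Hb}x$. Let $v$ be the minimal element of $\W_\Lb w$. The functor $\EE$ restricts to the corresponding functor for $\Lb$, because $\V$ does. The datum sends the sub-bimodule $\HH^{\Lb_\Hb}_{\dot x\F}*\Delta_x$ onto a block of $\HH^\Lb_{\dot v\F}*\Delta_v$, and sends $\Delta_x$ to $\Delta_{wv^{-1}}*\Delta_v$. The element $wv^{-1}$ is minimal in its block for $\Lb$, because $v\F$ preserves the positive roots of $\Lb$ and $w\F$ preserves those of $\Lb_\Hb$. So this is a transfer datum for $(\Lb,\dot v\F,s)$, and (T2) gives the first isomorphism.

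By (T2), $\II_\lambda\nabla_t(N)$ lies in the subcategory generated by the $\tr(\nabla_y)$ with $y\in\W_\Lb w$. So it is the $*$-extension of its restriction to $t^\G$.

The cone of $\Delta_t(N)\to\nabla_t(N)$ is built from the other strata. By \eqref{eq:trans} and (T2), it lies in the subcategory generated by the $\tr(\Delta_y)$ with $y\in\W_s^\circ\setminus\W_{\Lb_\Hb}x$. For such $y$ we have $yw_\beta\notin\W_\Lb w$, since $\W_\Lb\cap\W_s^\circ=\W_{\Lb_\Hb}$. So the image of the cone under $\II_\lambda$ restricts to zero on $t^\G$. Therefore $\II_\lambda\nabla_t(N)$ and $\II_\lambda\Delta_t(N)$ have the same restriction to $t^\G$, naturally in $N$. This gives the second isomorphism.
\end{proof}

\subsection{The source of the transfer bimodule}

The functor $\II$ is $\Lambda$-linear and continuous. So it is the tensor product with the complex of $\G^\F\times\Hb^\F$-modules $M^\circ=\II(\Lambda\Hb^\F e_1)$. Let $\cX_\G$ be the family of matching subgroups.

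\begin{thm}\label{thm:source}
For every transfer datum, $M^\circ$ is a lattice in degree $0$ and belongs to $\cP(\G^\F\times\Hb^\F,\cX_\G,\sigma_\G)$.
\end{thm}
\begin{proof}
We argue by induction on $\dim\G$.

\emph{Step 1: the case $\Phi_s=\Phi$.} Here $(\Hb,\F)\cong(\G,\F)$ and $\sigma_\G=0$. The Kummer sheaf of $s$ extends to a character sheaf of rank one on $\G$. Tensoring with it identifies the Whittaker modules, so it gives $\EE$ \cite[\S3.8.3]{E}. With its natural Frobenius structure, its trace is the twist by a linear $\ell'$-character of $\G^\F$.

Any other datum differs from this one by a monoidal automorphism $c$ of the identity. Write $c_w=e^{\lambda-w\lambda}u/w(u)$ as in Lemma \ref{lem:rigid}. The factor $u/w(u)$ does not change the isomorphism class of the datum, since multiplication by $u$ through the monodromy removes it.

For the other factor, regard $\lambda$ as a loop in the adjoint torus $\T_{\mathrm{ad}}$. Lift it through the Lang covering to a path $\gamma$ from $1$ to a point $a\in\T_{\mathrm{ad}}^\F$. Parallel transport along $\gamma$ is a monoidal isomorphism from the identity of $\HH^\Hb$ to $\Ad(a)$. It changes the natural Frobenius structure of $\Ad(a)$ by the monodromy along the loop $\gamma^{-1}\F(\gamma)=\lambda$. With a suitable orientation of the loop, this monodromy acts on $\Delta_w$ by $e^{\lambda-w\lambda}$. So this factor induces the automorphism $\Ad(a)$ of $\G^\F$.

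Thus $M^\circ$ is $\Lambda\G^\F e_1$ twisted by $\Ad(a)$ and by a linear $\ell'$-character. It belongs to $\cP(\G^\F\times\Hb^\F,\cX_\G)$.

\emph{Step 2: choice of a tilting sheaf.} Assume $\Phi_s\ne\Phi$, and let $b$ be a unipotent block of $\Hb^\F$ with defect group $D$. We claim that \eqref{eq:gen} holds for some $\lambda$ which is not central in $\G$ and some admissible tilting $\cT$.

If $\Q\Phi_s\neq\Q\Phi$, take $\lambda$ central in $\Hb$ but not in $\G$. Then $\cZ^\Hb_\lambda=\mathrm{pt}/\Hb^\F$, and we take $\cT=\Lambda\Hb^\F b$.

Otherwise $s$ is isolated and non-central. In some irreducible component of $\Phi^\vee$, the subsystem $\Phi_s^\vee$ is obtained by deleting from the extended Dynkin diagram a node with label $m>1$. The label $m$ divides the order of $s$ \cite{Bon}, so $\ell\nmid m$. In classical types $m=2$, and all the resulting components are of type $A_1$, $A_3$, $B$, $C$ or $D$. In exceptional types, the diagrams show that there is a component of one of the following types:
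$$\begin{array}{c|c|c|c|c}
m&2\text{ or }4&3&5&6\\\hline
\text{type}&A_1,\ A_3,\ A_7,\ B_4,\ D_8&A_2,\ A_8&A_4&A_1
\end{array}$$
In every case $\ell$ is very good for this component, so Proposition \ref{prop:gen} applies.

After moving $s$, we may assume that $\lambda$ is dominant for $\G$. We may also replace $\cT$ by its unipotent summand, which is still admissible tilting and satisfies \eqref{eq:gen}.

\emph{Step 3: transport to $\G$.} On $\G$, define admissibility by the set of matching pairs in $\G\times D$. We claim that $\II_\lambda(\cT)\otimes\mu(\sigma_\G|_D)$ is admissible tilting. Let $t$ be a stratum for $\Hb$, and use the notation of Proposition \ref{prop:strata}. By that proposition, it suffices to show that $\II^\Lb(e_1N)\otimes\mu(\sigma_\G|_D)$ is admissible for $t^\G$ whenever $N$ is admissible for $t$.

We may take $N=\Ind_Q^{S_t\times D}\mu(\tau_\Hb)$. Here $Q$ is the graph of an embedding $\phi:D'\to S_t$, with $D'\le D$ and $\phi(x)$ conjugate to $x$ in $\Hb$ for all $x\in D'$. Since $\lambda$ is not central, $\Lb\neq\G$. So the theorem holds for the bimodule $M_\Lb^\circ$ of $\II^\Lb$. We have
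$$\II^\Lb(e_1N)=\Ind_{S_{t^\G}\times D'}^{S_{t^\G}\times D}\bigl(\phi^*M^\circ_\Lb\otimes\mu(\phi^*\tau_\Hb)\bigr).$$
Hence $\II^\Lb(e_1N)\otimes\mu(\sigma_\G|_D)$ is a summand of a sum of lattices
$$\Ind_{Q'}^{S_{t^\G}\times D}\mu(\phi^*\sigma_\Lb+\phi^*\tau_\Hb+\sigma_\G),$$
where $(1\times\phi)(Q')$ is matching for $(\Lb,\Lb_\Hb)$. Such a $Q'$ consists of matching pairs for $(\G,\Hb)$. Moreover $\sigma_\G=\phi^*\sigma_\G$ on $D'$. By Proposition \ref{prop:sigma}, the dimension function above is $\equiv\tau_\G$. This proves the claim.

\emph{Step 4: conclusion.} By Theorem \ref{thm:sections} applied to $\G$, the object
$$\II(\ch\cT)\otimes\mu(\sigma_\G|_D)=\ch\bigl(\II_\lambda(\cT)\otimes\mu(\sigma_\G|_D)\bigr)$$
lies in $\cP(\G^\F\times D,\cX_\G)$. So $\II(\ch\cT)$ lies in $\cP(\G^\F\times D,\cX_\G,\sigma_\G)$. By \eqref{eq:gen}, $M^\circ b$ is a summand of the lattice induced from it to $\G^\F\times\Hb^\F$. Summing over $b$ proves the theorem.
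\end{proof}

\subsection{Proof of Theorem \ref{main}}

Put $\mathcal A=\Lambda\G^\F e_s$ and $\mathcal B=\Lambda\Hb_s^\F e_1$.

\emph{Points (i) and (ii).} We have $\HH_{[s,\F s]}=\HH_{[s,s]}*\Delta_{w_\beta}$. So the trace of Theorem \ref{thm:hecke} restricts, by (T4), to an equivalence $\DD(\mathcal B)\to\DD(\mathcal A)$. It sends $\tr(\Delta_x)$ to $\tr(\Delta_{xw_\beta})$ for $x\in\W_s^\circ$. This is the asserted compatibility with Deligne--Lusztig complexes.

The equivalence is given by a complex of bimodules $M$. Its composite with induction from $\Hb^\F$ is $\II$, so $M$ restricts to $M^\circ$ on $\G^\F\times\Hb^\F$. The index of $\Hb^\F$ in $\Hb_s^\F$ is prime to $\ell$, by Lemma \ref{lem:gamma}. By Theorem \ref{thm:source}, $M$ is therefore a lattice in $\cP(\G^\F\times\Hb_s^\F,\cX_\G,\sigma_\G)$. This proves (ii). In particular $M$ is projective on both sides. Since it induces a derived equivalence, it induces a Morita equivalence.

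\emph{Point (iii).} Let $D$ be a Sylow $\ell$-subgroup of $\Hb_s^\F$, and put $\sigma=\sigma_\G|_D$. Let $E$ be the complex $E_\sigma$ of Section \ref{sec:lattices}, shifted so that its cohomology $\mu=\mu(\sigma)$ lies in degree $0$. Put
$$X=\Ind_{\G^\F\times D}^{\G^\F\times\Hb_s^\F}(M\otimes\mu^*\otimes E).$$
The terms of $X$ are $\ell$-permutation lattices with matching vertices, and $M$ is a summand of $H^0(X)$. The function $\sigma_\G$ is invariant under $\Hb_s^\F$. So, by the Mackey formula, $X(Q)$ has cohomology only in degree $\sigma_\G(\mathrm{pr}_2Q)-\sigma_\G(1)$, for every $\ell$-subgroup $Q$.

By Lemma \ref{lem:bouc}, $X\otimes X^*$ is homotopy equivalent to $\End_\Lambda(H^0X)$. So the endomorphisms of $X$ up to homotopy are the endomorphisms of $H^0(X)$, and the same holds over every subgroup. Hence $X$ has a summand $C$, a complex of $(\mathcal A,\mathcal B)$-bimodules, with cohomology $M$. By Higman's criterion, each block component of $C$ is, up to homotopy, a summand of a complex induced from a vertex of the corresponding component of $M$.

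View $C\otimes_\Lambda C^*$ as a complex of $\G^\F\times\Hb_s^\F\times\G^\F$-modules, with $\Hb_s^\F$ acting diagonally. All its Brauer quotients have cohomology only in degree $0$. By Lemma \ref{lem:bouc}, it is homotopy equivalent to $M\otimes_\Lambda M^*$. Taking coinvariants gives $C\otimes_{\mathcal B}C^*\simeq M\otimes_{\mathcal B}M^*\cong\mathcal A$. So the unit $\mathcal A\to C\otimes_{\mathcal B}C^*$ is a homotopy equivalence.

We finish as in \cite[Theorem 2.1]{Ric}. The unit and counit maps $\mathcal B\to C^*\otimes_{\mathcal A}C\to\mathcal B$ of the two adjunctions are quasi-isomorphisms. So $C^*\otimes_{\mathcal A}C\cong\mathcal B\oplus C'$, where $C'$ is the kernel of the counit. The triangle identity gives $C\otimes_{\mathcal B}C'\simeq0$. As $C'^*$ is a summand of $C^*\otimes_{\mathcal A}C$, the complex of bimodules $C'^*\otimes_{\mathcal B}C'=\End^\bullet_{\mathcal B}(C')$ is contractible. Taking $\mathcal B$-invariants shows that $C'\simeq0$. So $C$ is a splendid Rickard complex.

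Finally, the equivalence of \cite{E} is also the trace of an equivalence which restricts to a transfer datum. So the proofs of (ii) and (iii) apply to it. \qed

\end{document}
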